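\documentclass[12pt]{amsart}
\usepackage{amsmath,amscd,amsthm,amssymb,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigadd}[bigthm]{Addendum}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{out}{Outline}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Qd}{Quad}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Poincar\'e surgery in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fundamental Theorem of Poincar\'e surgery with no restriction on the dimension or on the fundamental group. We also show that the group of obstructions to Poincar\'e transversality injects into the Wall group in every dimension, and is isomorphic to it from dimension four on. Above dimension two, the proofs use neither manifolds nor Poincar\'e embeddings.
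\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Surgery on manifolds needs a lower bound on the dimension because it proceeds by embedding spheres. Such bounds have persisted in Poincar\'e surgery, where the manifolds are replaced by Poincar\'e duality spaces. Klein gave a homotopy theoretic proof of the Fundamental Theorem of that subject for simply connected spaces of dimension $d\ge 7$ or $d=5$ \cite{K1}, and subsequently for arbitrary fundamental groups when $d\ge 8$ \cite{K2}.

In this paper we show that no bound is needed.

\subsection{The Fundamental Theorem}
Let $(X,\partial X)$ be a homotopy finite Poincar\'e pair of dimension $d$ with Spivak fibration $\xi$. We assume that $X$ is connected; its boundary may be empty. Write $\pi=\pi_1(X)$ and $w=w_1(\xi)$. A {\it Poincar\'e normal map} $(f,b)$ will mean a degree one map of Poincar\'e pairs $f\colon (M,\partial M)\to (X,\partial X)$ which is a homotopy equivalence on boundaries, together with an equivalence $b$ from the Spivak fibration of $M$ to $f^*\xi$. Ranicki's quadratic kernel \cite{R2} defines the surgery obstruction
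\[
\sigma(f,b)\in L_d(\pi,w),
\]
where $L_*=L_*^h$ denotes the $4$-periodic Wall groups. It vanishes for homotopy equivalences and is invariant under normal cobordism rel boundary. All cobordisms here are Poincar\'e cobordisms.

\begin{bigthm}[Fundamental Theorem]\label{A}
Let $d\ge 0$ and $\pi$ be arbitrary. If $\sigma(f,b)=0$, then $(f,b)$ is normally cobordant rel boundary to a homotopy equivalence.
\end{bigthm}

\begin{bigthm}[Realization]\label{B}
If $d\ge 4$, then every element of $L_d(\pi,w)$ is the surgery obstruction of a $\lfloor d/2\rfloor$-connected Poincar\'e normal map to $X$ which is the identity on the boundary.
\end{bigthm}

Theorem \ref{B} is false for $d\le 2$. We do not decide the case $d=3$. We show, however, that its truth for the $3$-torus would give a negative answer to Wall's question of whether aspherical Poincar\'e spaces of dimension three are homotopy equivalent to manifolds (Proposition \ref{prop:three}).

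\subsection{Transversality}
Now let $X$ be any connected space of finite type with a stable spherical fibration $\xi$, and define $\pi$ and $w$ as before. The Pontryagin--Thom map from Poincar\'e bordism to the homotopy of the Thom spectrum lies in an exact sequence
\[
\cdots\to \cF_d(X,\xi)\to \Omega^P_d(X,\xi)\to \pi_d(X^\xi)\to \cF_{d-1}(X,\xi)\to\cdots,
\]
and there is a surgery obstruction homomorphism
\[
\sigma'\colon \cF_d(X,\xi)\to L_d(\pi,w)
\]
(see \cite[\S\S3--4]{K1}, and \S\ref{sub:normal} and \S\ref{sec:obstruction} below). By \cite[thm.~C]{K2}, $\sigma'$ is an isomorphism for $d\ge 8$.

\begin{bigthm}\label{C}
The homomorphism $\sigma'$ is injective for all $d\ge 0$. It is an isomorphism for $d\ge 4$.
\end{bigthm}

Thus in every dimension a class in $\pi_d(X^\xi)$ comes from a Poincar\'e space if and only if its obstruction in $L_{d-1}(\pi,w)$ vanishes, and there is an exact sequence
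\[
\cdots\to\pi_5(X^\xi)\to L_4(\pi,w)\to \Omega_4^P(X,\xi)\to \pi_4(X^\xi)\to L_3(\pi,w).
\]

Apart from the cases $d\le 2$, all three theorems come from a single construction.

\begin{bigthm}\label{D}
Let $(Y,P)$ be a (normal, Poincar\'e) pair of dimension $n\ge 4$, with $Y$ connected, and let $k=\lfloor n/2\rfloor$. Then the obstruction $\sigma'(Y,P)\in L_{n-1}(\pi_1(Y),w)$ vanishes if and only if there are a Poincar\'e pair $(W,P)$ and a $k$-connected map $W\to Y$ rel $P$ which preserves normal invariants.

Moreover, let $N$ be any quadratic Poincar\'e null-cobordism of the complex defining $\sigma'(Y,P)$ such that $H_j(N)=0$ for $j<k$. Then $W$ can be chosen so that the fiber of $C_*(\tilde W)\to C_*(\tilde Y)$ is chain equivalent to $N$.
\end{bigthm}

\begin{bigadd}\label{E}
Theorems \ref{A}--\ref{D} also hold for finitely dominated Poincar\'e spaces, with $L^p_*$ in place of $L^h_*$.
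\end{bigadd}

\subsection{Historical background}
The homotopy theoretic program for Poincar\'e surgery is due to Browder. Quinn introduced normal spaces and announced high dimensional results of the above kind \cite{Q}, but his argument has a gap (see \cite[\S1.3]{K1}). Proofs using manifold theory were developed by Levitt \cite{Le}, Jones \cite{J}, Hodgson \cite{Ho}, and Hausmann and Vogel \cite{HV}. The resulting exact sequence is usually stated for $d\ge 5$, as in \cite{R5}. In that range the new feature of Theorems \ref{A}--\ref{C} is the proof. It is manifold-free also for $d=5,6,7$, where \cite{K1} and \cite{K2} cover only trivial $\pi$ and $d\ne 6$.

To our knowledge, the statements of Theorems \ref{A} and \ref{C} are new for $d=3,4$. Hillman, who proved that Poincar\'e spaces of dimension three bound, remarks on the absence of a treatment of low dimensions \cite{Hi}. When $M$ is a manifold and $b$ is a bundle map, these cases of Theorem \ref{A} can be extracted from homology surgery and stable surgery \cite{CS}, \cite{KT}. However, a Poincar\'e space of dimension four need not receive any such normal map \cite{HM}. For $d=4$, Theorem \ref{B} is close to the known device of adding $2$-spheres and changing the attaching map of the top cell \cite{W2}, \cite{HM}. The cases $d\le 2$ are easy consequences of the classification of Poincar\'e spaces in those dimensions.

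\subsection{Remarks on the approach}
We perform no geometric surgeries. The cobordism $W$ is first built as a parametrized spectrum over $Y$, and is then destabilized in one step. Since the map $W\to Y$ is to be $k$-connected, destabilization is a metastable problem when $n\le 3k-1$, and this inequality holds for every $n\ge 4$. There is then a single obstruction, which is quadratic. An algebraic null-cobordism trivializes it.

The destabilization theorem we use (Theorem \ref{thm:destab}) is a fiberwise form of a theorem of Klein on suspension spectra \cite[thm.~A and \S4]{K4}. Fiberwise desuspension in the stable range underlies his embedding theorem \cite{K3}. The use of parametrized spectra and the Tate construction in $L$-theory, and their comparison with chain complexes by the Hurewicz theorem, come from Weiss and Williams \cite{WW} (see also \cite{Nine}). The algebraic surgery is Ranicki's.

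\begin{out}
Section \ref{sec:prelim} fixes notation and collects standard facts. In section \ref{sec:destab} we prove the destabilization theorem. Section \ref{sec:obstruction} describes the surgery obstructions in a form adapted to it. Theorem \ref{D} is proved in section \ref{sec:D}, and the other main results in section \ref{sec:ABC}. Section \ref{sec:low} treats $d\le 2$, and realization for $d=3$.
\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We work in the $\infty$-categories of spaces, spectra and chain complexes. Thus limits and colimits are homotopy limits and colimits, and a commutative diagram includes its homotopies. Chain complexes are regarded as spectra when convenient. The cofiber of $A\to B$ is written $B/A$. A spectrum is {\it $k$-connective} if its homotopy groups vanish below degree $k$. A map is {\it $k$-connected} if its fibers are $(k-1)$-connected.

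For a spectrum $E$, set
\[
D_2E=(E\wedge E)_{h\Z_2},\qquad D^2E=(E\wedge E)^{h\Z_2}.
\]
The cofiber of the norm $D_2E\to D^2E$ is the Tate construction $(E\wedge E)^{t\Z_2}$. It is an exact functor of $E$. It receives a natural map from $E$, the {\it Tate diagonal}, which on suspension spectra is induced by the diagonal of spaces \cite[\S III.1]{NS}.

\subsection{Normal pairs}\label{sub:normal}
Stable spherical fibrations have virtual dimension zero, and their pullbacks are denoted by the same letter. A {\it normal pair} of dimension $n$ is a map of homotopy finite spaces $P\to Y$, a stable spherical fibration $\xi$ on $Y$, and a {\it normal invariant}
\[
\rho\colon S^n\to Y^\xi/P^\xi .
\]
Its boundary is denoted $\alpha_P\colon S^{n-1}\to P^\xi$. The Hurewicz map and the Thom isomorphism turn $\rho$ and $\alpha_P$ into homology classes $[Y]$ and $[P]$. The pair is {\it (normal, Poincar\'e)} if $P$ is a Poincar\'e space with fundamental class $[P]$. It is a {\it Poincar\'e pair} if, in addition, $\cap[Y]\colon H^{n-*}(Y)\to H_*(Y,P)$ is an isomorphism for all local coefficients (twisted on one side by the orientation sheaf). In that case $\xi$ is the Spivak fibration. For connected $Y$ it is enough that $\cap[Y]\colon C^{n-*}(\tilde Y)\to C_*(\tilde Y,\tilde P)$ be a chain equivalence over $\Z[\pi_1(Y)]$. The space $P$ may be empty or disconnected.

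The group $\cF_d(X,\xi)$ consists of the bordism classes of pairs $(P,\alpha)$, where $P\to X$ is a map and $\alpha\in\pi_{d+1}(X^\xi/P^\xi)$ is a class whose boundary makes $P$ a Poincar\'e space of dimension $d$. Addition is disjoint union. The class of $(P,\alpha)$ is zero precisely when there is a Poincar\'e pair $(W,P)$ over $X$ whose normal invariant maps to $\alpha$.

\subsection{Algebraic cobordisms}\label{sub:alg}
Let $\Lambda=\Z[\pi]$, with the $w$-twisted involution. For a complex $C$ of $\Lambda$-modules set
\[
\Sym(C)=(C\otimes_\Lambda C)^{h\Z_2},\qquad \Qd(C)=(C\otimes_\Lambda C)_{h\Z_2}.
\]
In this subsection all complexes are equivalent to bounded complexes of finitely generated free modules. Negative degrees are allowed.

A {\it symmetric complex} of dimension $d$ is a complex $C$ with a $d$-cycle in $\Sym(C)$. It is {\it Poincar\'e} if the resulting map $C^{d-*}\to C$ is an equivalence. A {\it cobordism} $(N;A,A')$ of dimension $n=d+1$ between symmetric complexes $A$ and $A'$ consists of maps $A\to N\leftarrow A'$ and a homotopy between the images of the two cycles in $\Sym(N)$. It determines a class in $H_n(N/A'\otimes_\Lambda N/A)$, and hence a {\it duality map}
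\[
(N/A')^{n-*}\to N/A.
\]
The cobordism is {\it Poincar\'e} if both ends are Poincar\'e and this map is an equivalence. It is a {\it null-cobordism} if $A'=0$. Quadratic complexes and cobordisms are defined using $\Qd$. They are symmetrized by the norm, and are called Poincar\'e if their symmetrizations are. The group $L_d(\pi,w)$ is the group of $d$-dimensional quadratic Poincar\'e complexes modulo Poincar\'e cobordism.

We use three standard facts (\cite[\S\S3--4]{R1}, \cite[\S1]{R4}).
\begin{enumerate}
\item[(A1)] If $A$ is Poincar\'e and the duality map of $(N;A,A')$ is an equivalence, then $A'$ is Poincar\'e.
\item[(A2)] Let $(N;A,A')$ be Poincar\'e, and let $(N';A',A'')$ have Poincar\'e ends. Then the union $(N\cup_{A'}N';A,A'')$ is Poincar\'e if and only if $(N';A',A'')$ is.
\item[(A3)] An $n$-dimensional quadratic Poincar\'e null-cobordism $(N;A,0)$ can be changed by algebraic surgeries, leaving $A$ fixed, so that $N$ is $\lfloor n/2\rfloor$-connective. If $A=0$, this does not change the class of $N$ in $L_n(\pi,w)$.
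\end{enumerate}
The first two follow from the five lemma. For the third, let $H_j(N)$ be the lowest nonzero homology module, and suppose $2j+2\le n$. This module is finitely generated. A generator $x$ is dual to a map $N/A\to\Sigma^{n-j}\Lambda$. Algebraic surgery on this map is unobstructed, because $\Qd(\Sigma^{n-j}\Lambda)$ is $(n+1)$-connective. It kills $x$ and has no other effect on homology in degrees $\le j$.

\subsection{Parametrized spectra}
Fix a homotopy finite space $Y$ with a stable spherical fibration $\xi$. A {\it spectrum over $Y$} is a functor $y\mapsto E_y$ from $Y$ to spectra. Functors of spectra, such as $\wedge$ and $D_2$, are applied fiberwise, and connectivity is measured on fibers. For a map $Z\to Y$ with fibers $Z_y$, let $S[Z]$ have fibers $\Sigma^\infty_+Z_y$. Thus $S:=S[Y]$ is the constant sphere spectrum.

A {\it $j$-cell} is an object $\Sigma^jS[\{y\}]$, $j\in\Z$. We call $E$ {\it finite} if it is built from finitely many cells, and write $\dim E\le m$ if these can be taken of dimension $\le m$. An $m$-connected map has the lifting property with respect to any map whose cofiber has dimension $\le m$. The Thom spectrum functor
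\[
\ell(E)=\colim_Y\,(\xi\wedge E)
\]
preserves colimits and satisfies $\ell(S[Z])=Z^\xi$.

Suppose given a map $c\colon Y\to B\pi$ and an identification of $c^*\Z^w$ with the orientation sheaf of $\xi$. Pushing $E$ forward along $c$ and smashing with $H\Z$ gives a complex of $\Lambda$-modules $CE$. The complex $CZ:=CS[Z]$ is the chain complex of the induced $\pi$-covering of $Z$. The Thom class and the unit maps $E\to c^*CE$ give a natural symmetric pairing
\[
\mu\colon \ell(E\wedge E')\to (\Z^w\otimes CE\otimes CE')_{h\pi}=CE\otimes_\Lambda CE'.
\]
It induces maps $\ell(D_2E)\to\Qd(CE)$ and $\ell(D^2E)\to\Sym(CE)$, also denoted $\mu$, which commute with the norm. The fiberwise diagonal of $Z$ gives a composite
\begin{equation}\label{eq:symm}
Z^\xi\to\ell(D^2S[Z])\xrightarrow{\ \mu\ }\Sym(CZ).
\end{equation}
This is the Hurewicz--Thom map followed by the usual symmetric construction, since $Z\to Z\times_YZ\to Z\times_{B\pi}Z$ is the diagonal.

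\begin{lem}\label{lem:dual}
There are a finite spectrum $\DD$ over $Y$ with $\dim\DD\le 0$ and a natural equivalence $\ell(E)\simeq\hom(\DD,E)$. Moreover $C\DD\simeq (CY)^{-*}$, and for $z\in\pi_n\ell(E)$ the corresponding map $\Sigma^n\DD\to E$ induces on chains the slant product with $\mu(z)\in H_n(CY\otimes_\Lambda CE)$.
\end{lem}

\begin{proof}
We claim that for finite $G$ the functor $E\mapsto\ell(G\wedge E)$ is corepresented by a finite object $G^\vee$, and that $\mu$ takes the universal class in $\pi_0\ell(G\wedge G^\vee)$ to a duality between $CG$ and $CG^\vee$. If $G$ is a $j$-cell at $y$, the functor is $E\mapsto\Sigma^j\xi_y\wedge E_y$. Then $G^\vee$ is a $(-j)$-cell and the claim is clear. The general case follows by induction over cells. Take $\DD=S^\vee$, noting that $S$ has one $j$-cell for each $j$-cell of $Y$. The last assertion is the naturality of $\mu$.
\end{proof}

We use the same letter for $z\colon S^n\to\ell(E)$ and for the map $\Sigma^n\DD\to E$. For example, the normal invariant of a normal pair is a map $\rho\colon\Sigma^n\DD\to S/S[P]$, and it induces $\cap[Y]$ on chains.

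Suppose now that $Y$ is connected and $\pi=\pi_1(Y)$. Spectra over $Y$ are then modules over the connective ring spectrum $\Sigma^\infty_+\Omega Y$, and $C$ is base change to $\pi_0(\Sigma^\infty_+\Omega Y)=\Lambda$. So the Hurewicz theorem holds: a bounded below object $E$ is $j$-connective if and only if $CE$ is, and then $\pi_j(E_y)\cong H_j(CE)$. In particular, $C$ detects equivalences between bounded below objects.

\begin{lem}\label{lem:cells}
Assume that $Y$ is connected and $\pi=\pi_1(Y)$.
\begin{enumerate}[(i)]
\item If $F$ is $k$-connective, then $\mu\colon\ell(D_2F)\to\Qd(CF)$ is $(2k+1)$-connected.
\item Let $K$ be bounded below, let $L$ be a finite free complex concentrated in degrees $\le m$, and let $L\to CK$ be a map with $m$-connective cofiber. Then this map is induced by a map $\cL\to K$, where $\cL$ has one cell for each basis element of $L$.
\item If $E$ is finite and $a$-connective, and $\dim E\le b$ with $a<b$, then $E$ has a finite cell structure whose cells have dimensions in $[a,b]$.
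\end{enumerate}
\end{lem}

\begin{proof}
(i). If $E$ and $E'$ are $0$-cells, then $\mu\colon \ell(E\wedge E')\to CE\otimes_\Lambda CE'$ is the $1$-connected map $\Sigma^\infty_+\Omega Y\to H\Lambda$. Both sides preserve colimits in each variable, so $\mu$ is $(2k+1)$-connected for $E=E'=F$. Now take homotopy orbits.

(ii). Suppose that $\cL_{j-1}\to K$ realizes the restriction to the $(j-1)$-skeleton $L^{j-1}$, where $j\le m$. The complex $C(K/\cL_{j-1})$ is an extension of $CK/L$ by $L/L^{j-1}$, so it is $j$-connective. Attaching a $j$-cell to $\cL_{j-1}$ and extending the map to $K$ amounts to choosing an element of $\pi_j((K/\cL_{j-1})_y)$, and likewise for chain complexes. By the Hurewicz theorem, the homology classes given by the basis of $L_j$ lift to such elements.

(iii). Let $B$ be the cellular complex of $E$, and suppose that its lowest nonzero module $B_j$ has $j<a$. Then $B_{j+1}\to B_j$ is split surjective. So $B_j$ can be traded for a copy of itself in degree $j+2\le b$, without changing the homotopy type. Eventually we obtain a finite free complex $L$ in degrees $[a,b]$ and an equivalence $L\to CE$. Apply (ii).
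\end{proof}

\section{Destabilization}\label{sec:destab}

\subsection{The quadratic approximation}
In this subsection there is at first no base space. Let $\cA$ be the $\infty$-category of bounded below spectra $T$ equipped with a map $\epsilon\colon T\to S$. Write $\bar T$ for the fiber of $\epsilon$. The functor $\Sigma^\infty_+$ from spaces to $\cA$ has a right adjoint $\Omega^\infty_1$, given by the fiber of $\Omega^\infty T\to\Omega^\infty S$ over $1$. Set
\[
\Gamma T=\Sigma^\infty_+\Omega^\infty_1T,
\]
and let $e\colon\Gamma T\to T$ be the counit. The diagonal of the space $\Omega_1^\infty T$, followed by $e\wedge e$, defines $\Delta\colon\Gamma T\to D^2T$. Let $q$ be the composite
\[
D^2T\to T\wedge T\xrightarrow{\epsilon\wedge 1}T.
\]
It has a preferred null homotopy on $D^2\bar T$, and there is a preferred homotopy $q\Delta\simeq e$.

\begin{prop}\label{prop:R}
There are a functor $R$ from $\cA$ to spectra and natural maps
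\[
e_2\colon\Gamma T\to RT,\qquad p\colon RT\to T,\qquad \delta\colon RT\to D^2T,
\]
with $pe_2=e$ and $\delta e_2=\Delta$, having the following properties.
\begin{enumerate}[(i)]
\item The fiber of $p$ is $D_2\bar T$. The restriction of $\delta$ to it is the norm, followed by $D^2\bar T\to D^2T$.
\item There is a natural homotopy $q\delta\simeq p$ which extends $q\Delta\simeq e$ and respects the null homotopies on $D_2\bar T$.
\item The map $T=RT/D_2\bar T\to D^2T/D_2T$ induced by $\delta$ is the Tate diagonal.
\item If $\bar T$ is $k$-connective, $k\ge1$, then $e$ and $p$ are $2k$-connected and $e_2$ is $3k$-connected.
\end{enumerate}
\end{prop}

\begin{proof}
We use Goodwillie calculus \cite{G}, \cite[\S6.1]{Lu}. The Taylor tower of $F\mapsto\Sigma^\infty\Omega^\infty F$ has first stage $F$, and its $j$-th layer is $(F^{\wedge j})_{h\Sigma_j}$. If $F$ is $k$-connective with $k\ge 1$, then the map to the $j$-th stage is $(j+1)k$-connected (\cite{AK}, \cite[\S3]{K4}).

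If $\bar T$ is $k$-connective with $k\ge 1$, then $T\simeq S\vee\bar T$, so $e$ is $2k$-connected. Therefore $e$ exhibits $T\mapsto T$ as the excisive approximation of $\Gamma$ on $\cA$. In other words:
\begin{itemize}
\item[$(*)$] every natural map from $\Gamma$ to an excisive functor factors through $e$, and the space of factorizations is contractible.
\end{itemize}

Let $\Theta T=D^2T/D_2\bar T$. This functor has a natural filtration with quotients
\[
(\bar T\wedge\bar T)^{t\Z_2},\qquad \bar T,\qquad D^2S,
\]
because $(T\wedge T)/(\bar T\wedge\bar T)$ is an extension of $S\wedge S$ by the $\Z_2$-spectrum induced from $\bar T$. Hence $\Theta$ is excisive, and $(*)$ provides a natural commutative square
\[
\begin{CD}
\Gamma T @>\Delta>> D^2T\\
@VeVV @VVV\\
T @>\kappa>> \Theta T.
\end{CD}
\]
Define $RT=T\times_{\Theta T}D^2T$, with the evident maps $e_2$, $p$ and $\delta$. Then (i) is clear. The map $q$ induces $\bar q\colon\Theta T\to T$. Both $\bar q\kappa$ and the identity factor $e$ through itself, so by $(*)$ they agree under $\Gamma$. This gives (ii). The same uniqueness, applied to the Tate construction, gives (iii).

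In (iv), only the assertion about $e_2$ remains. Put $T=S\vee F$ and regard everything as a functor of $F$. By (i), $R$ is $2$-excisive and $e_2$ induces an equivalence on first Taylor approximations. The second cross effect of $\Gamma$ is $\Sigma^\infty\Omega^\infty F_1\wedge\Sigma^\infty\Omega^\infty F_2$. The fiber of $\delta$ is excisive, so $\delta$ identifies the second cross effect of $R$ with that of $D^2T$, which is $F_1\wedge F_2$. The map between them induced by $\Delta$ is the smash product of the two counits, and it becomes an equivalence after linearizing in each variable. So $e_2$ is also an equivalence on second layers. Thus $R$ is the second Taylor approximation of $\Gamma$, and (iv) follows.
\end{proof}

Now apply these functors fiberwise over $Y$. For a space $Z$ over $Y$, the unit of the adjunction gives a natural section of $p$,
\[
\tau_Z\colon S[Z]\to\Gamma S[Z]\xrightarrow{e_2}RS[Z],
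\]
and $\delta\tau_Z$ is the fiberwise diagonal. Given a factorization $S[P]\to T\to S$ of the augmentation of $S[P]$, we regard $\Gamma T$ and $RT$ as objects under $S[P]$ by means of the unit and $\tau_P$.

\subsection{The destabilization theorem}

\begin{thm}\label{thm:destab}
Let $P\to Y$ be a map of homotopy finite spaces, with $Y$ connected. Let $S[P]\to T\to S$ be a factorization of the augmentation, with $T$ finite. Assume that $k\ge 2$, that $\bar T$ is $k$-connective, and that
\[
\dim T/S[P]\le 3k-1.
\]
Let $\tau\colon T\to RT$ be a section of $p$ under $S[P]$.

Then there are a factorization $P\to W\to Y$, with $W$ homotopy finite and $W\to Y$ $k$-connected, and an equivalence $S[W]\simeq T$ under $S[P]$ and over $S$, under which $\tau_W$ and $\tau$ are homotopic as maps under $S[P]$.
\end{thm}

\begin{proof}
Let $Z\to Y$ have fibers $\Omega_1^\infty T_y\simeq\Omega^\infty\bar T_y$. It is a $k$-connected map under $P$, and $S[Z]=\Gamma T$. Since $e_2$ is $3k$-connected, $\tau$ lifts under $S[P]$ to
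\[
s\colon T\to S[Z].
\]
This is a section of $e$. Its cofiber is therefore equivalent to the fiber of $e$, which is $2k$-connective. We will realize $s$ by a map of spaces.

Take $(Y,P)$ to be a finite CW pair, and let $V$ be the union of $P$ and the $k$-skeleton of $Y$. The $k$-connected map $V\to Y$ lifts rel $P$ to $g\colon V\to Z$. Put $u=e\circ S[g]\colon S[V]\to T$. The maps $su$ and $S[g]$ agree after composition with $e$. As $e$ is $2k$-connected and $\dim S[V]/S[P]\le k<2k$, they are homotopic under $S[P]$.

Both $S[V]\to S$ and $T\to S$ are $k$-connected, so $T/S[V]$ is $k$-connective. It is finite, of dimension $\le\max(3k-1,k+1)=3k-1$. By Lemma \ref{lem:cells}(iii) there is a filtration
\[
S[V]=T_{k-1}\to T_k\to\cdots\to T_{3k-1}=T,
\]
in which $T_j/T_{j-1}$ is a finite wedge of $j$-cells. Starting from $V_{k-1}=V$, we construct spaces $V_j\to Z$ by attaching $j$-cells to $V_{j-1}$, together with equivalences $S[V_j]\simeq T_j$ under $S[P]$ and over $S[Z]$.

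Suppose that $U=V_{j-1}$ has been constructed, where $k\le j\le 3k-1$. It is obtained from $V$ by attaching cells of dimension $\ge k$, so $U\to Y$ is still $k$-connected. Thus the fibers $U_y$ and $Z_y$ are $(k-1)$-connected, and in particular simply connected. The map $T_j/T_{j-1}\to S[Z]/S[U]$ is given by finitely many elements of the stable homotopy group $\pi^s_j(Z_y/U_y)$. These determine the factorization $T_{j-1}\to T_j\to S[Z]$. It suffices to lift them through
\begin{equation}\label{eq:stab}
\pi_j(Z_y,U_y)\to\pi_j(Z_y/U_y)\to\pi_j^s(Z_y/U_y),
\end{equation}
since we may then attach cells to $U$ along the lifts.

Let $m=\min(j,2k)$. The object $S[Z]/S[U]$ is an extension of $S[Z]/T$ by $T/T_{j-1}$, so it is $m$-connective. By the relative Hurewicz theorem, the pair $(Z_y,U_y)$ is $(m-1)$-connected. By the Blakers--Massey theorem, the first map of \eqref{eq:stab} is onto if $j\le m+k-1$. By the Freudenthal theorem, the second is onto if $j\le 2m-1$. Both inequalities hold, because $m\ge k$ and $j\le 3k-1$. This completes the induction.

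Let $W=V_{3k-1}$. The map $S[W]\to S[Z]$ is identified with $s$ under $S[P]$. The adjoint $S[W]\to T$ of $W\to Z$ is a map under $S[P]$ and over $S$. It is identified with $es\simeq\mathrm{id}$, so it is an equivalence. By naturality it carries $\tau_W$ to $e_2s\simeq\tau$.
\end{proof}

\section{The surgery obstruction}\label{sec:obstruction}

\subsection{The surgery obstruction of a normal pair}
Let $(Y,P)$ be a (normal, Poincar\'e) pair of dimension $n=d+1$, with normal invariant $\rho\colon\Sigma^n\DD\to S/S[P]$. In this subsection and the next, $Y$ need not be connected and $c\colon Y\to B\pi$ is arbitrary.

\begin{defn}
A {\it stable model} for $(Y,P)$ is a factorization $S[P]\to T\to S$ of the augmentation, with $T$ finite, together with a lift $\rho_T\colon\Sigma^n\DD\to T/S[P]$ of $\rho$.
\end{defn}

Passing to cofibers identifies such factorizations with objects over $S/S[P]$. Hence there is an initial stable model
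\[
T_0=S\times_{S/S[P]}\Sigma^n\DD,
\]
characterized by the property that $\rho_{T_0}$ is an equivalence. We write $K=\bar T_0$. This is the fiber of $\rho$, so $CK$ is the fiber of $\cap[Y]$.

Let $T$ be any stable model. By Proposition \ref{prop:R}(i), there is a cofiber sequence
\[
S[P]\vee D_2\bar T\to RT\to T/S[P].
\]
Consequently $\rho_T$ amounts to the map $\alpha_P\colon S^d\to P^\xi$, a map
\[
\psi_T\colon S^d\to\ell(D_2\bar T),
\]
and a homotopy $\omega_T$ between their images in $\ell(RT)$. These data are natural in maps of stable models.

The cycle $\mu\psi_T$ is a quadratic structure on $C\bar T$. The homotopy $\mu\delta\omega_T$ defines a symmetric cobordism
\begin{equation}\label{eq:cob}
(CT;\,CP,\,C\bar T)
\end{equation}
from the symmetric Poincar\'e complex of $P$ to the symmetrization of $(C\bar T,\mu\psi_T)$.

\begin{lem}\label{lem:poincare}
For $T=T_0$ the cobordism \eqref{eq:cob} is Poincar\'e. In particular, $(CK,\mu\psi_{T_0})$ is a quadratic Poincar\'e complex of dimension $d$.
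\end{lem}

\begin{proof}
The duality map of \eqref{eq:cob} is given by a class in $H_n(CY\otimes_\Lambda CT/CP)$. This class is obtained by applying $\mu$ to the image of $\rho_T$ under the map
\[
RT/(S[P]\vee D_2\bar T)\to (T/\bar T)\wedge (T/S[P])=T/S[P]
\]
induced by $q\delta$. By Proposition \ref{prop:R}(ii), that image is $\rho_T$ itself. By Lemma \ref{lem:dual}, the duality map is therefore the chain map induced by $\rho_T$. For $T=T_0$ it is an equivalence. Now use (A1).
\end{proof}

\begin{defn}
The {\it surgery obstruction} of $(Y,P)$ is
\[
\sigma'(Y,P)=[CK,\mu\psi_{T_0}]\in L_d(\pi,w).
\]
\end{defn}

It is additive for disjoint unions. It vanishes for Poincar\'e pairs, since then $CK\simeq 0$.

\begin{rem}
Up to sign conventions, this is the quadratic boundary of Ranicki and Weiss (\cite[\S2]{R4}, \cite{We}, \cite[\S3]{KMM}), which is the obstruction used in \cite{K1}. That boundary is characterized as the quadratic end of the (symmetric, quadratic) Poincar\'e cobordism whose Thom complex is the algebraic normal complex of $(Y,P)$. Here the Thom complex is $CT_0/CK=CY$. It has the symmetric structure of $(Y,P)$, by naturality for the map of stable models $T_0\to S$. By Proposition \ref{prop:R}(iii), its chain bundle comes from the Tate diagonal of $\DD$, and the compatibility of the two structures comes from the naturality of the Tate diagonal for $\rho$. This is how the algebraic normal complex is defined. The proofs below do not use this comparison.
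\end{rem}

\subsection{Invariance}

\begin{lem}\label{lem:invariance}
Let $g\colon Y\to Y'$ be a map of (normal, Poincar\'e) pairs over $B\pi$ which is the identity on $P$ and preserves the spherical fibrations and normal invariants. Then $\sigma'(Y,P)=\sigma'(Y',P)$.
\end{lem}

\begin{proof}
Let $T_0$ and $T_0'$ be the initial stable models, with fibers $K$ and $K'$. The pushforward $g_!$ commutes with $\ell$, $C$ and $S[-]$. So $T=g_!T_0$ is a stable model for $(Y',P)$, and $CT=CT_0$. There is a map of stable models $T_0'\to T$, and $T=T_0'\cup_{K'}\bar T$.

The pair $(\psi_T,\omega_T)$ is the image of $(\psi_{T_0'},\omega_{T_0'})$. It is also the image of $(\psi_{T_0},\omega_{T_0})$, by the naturality of Proposition \ref{prop:R} for the maps of augmented spectra $(T_0)_y\to T_{g(y)}$. The resulting homotopy between the two images makes $(C\bar T;CK',CK)$ a quadratic cobordism. It also identifies the union of its symmetrization and $(CT_0';CP,CK')$ with $(CT_0;CP,CK)$. By Lemma \ref{lem:poincare} and (A2), the cobordism $(C\bar T;CK',CK)$ is Poincar\'e.
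\end{proof}

Let $(P,\alpha)$ represent an element of $\cF_d(X,\xi)$, and let $\pi=\pi_1(X)$. By compactness, $P\to X$ factors through a homotopy finite space $Y$ in such a way that $\alpha$ lifts to a normal invariant for $(Y,P)$. Any two such choices map to a third. By Lemma \ref{lem:invariance}, the element $\sigma'(Y,P)\in L_d(\pi,w)$ depends only on $(P,\alpha)$. It is additive. It vanishes when $(P,\alpha)$ bounds, since $Y$ may then be taken to be the null-bordism. We obtain the natural homomorphism
\[
\sigma'\colon\cF_d(X,\xi)\to L_d(\pi,w).
\]

\subsection{Normal maps and normal pairs}\label{sub:maps}
Let $(f,b)\colon M\to X$ be a Poincar\'e normal map of dimension $d$. Identify $\partial M$ with $\partial X$, and work over $Y=X$ with $\pi=\pi_1(X)$. Using $b$, the normal invariant of $M$ becomes a map $\alpha_M\colon S^d\to M^\xi/(\partial X)^\xi$. Since $f$ has degree one, $\alpha_X:=f\alpha_M$ is a normal invariant for $X$.

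By Poincar\'e duality and the Hurewicz theorem, $\alpha_X\colon\Sigma^d\DD\to S/S[\partial X]$ is an equivalence. So $S$ is the initial stable model for $(X,\partial X)$. As $S[M]$ is another stable model, we get a map
\[
f^!\colon S\to S[M]
\]
under $S[\partial X]$ and over $S$, with $f^!\alpha_X=\alpha_M$. Let $K_f$ be the fiber of $S[M]\to S$. The maps $\tau_Mf^!$ and $R(f^!)\tau_X$ are two lifts of $f^!$ to $RS[M]$ under $S[\partial X]$. Their difference is a map
\[
h_f=\tau_Mf^!-R(f^!)\tau_X\colon\ S/S[\partial X]\to D_2K_f.
\]
Set $\psi_f=h_f\alpha_X\in\pi_d\ell(D_2K_f)$. In $\pi_d\ell(RS[M]/S[\partial X])$ we then have
\begin{equation}\label{eq:kernel}
\tau_M\alpha_M=R(f^!)\tau_X\alpha_X+\psi_f.
\end{equation}
This equation characterizes $\psi_f$, because the section $\tau_M$ makes $D_2K_f$ a summand of $RS[M]/S[\partial X]$.

The complex $(CK_f,\mu\psi_f)$ is Ranicki's quadratic kernel. Indeed, the equation $f^!\alpha_X=\alpha_M$ shows that the pushforward of $f^!$ to $B\pi$ is equivariantly $S$-dual to the map of Thom spectra induced by $f$. It is therefore the umkehr map $\Sigma^\infty_+\tilde X\to\Sigma^\infty_+\tilde M$. By Proposition \ref{prop:R}(i) and (iii), the image of $h_f$ in $D_2S[M]$ is the failure of $f^!$ to commute with the diagonals, lifted through the norm by the naturality of the Tate diagonal. After pushing forward, this is the stable Hopf invariant of the umkehr map, which induces the quadratic construction on chains (\cite[\S1]{R2}, \cite{CR}). Finally, $K_f$ maps by an equivalence to the cofiber of $f^!$. Thus
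\[
\sigma(f,b)=[CK_f,\mu\psi_f].
\]

\begin{lem}[{Compare \cite[lem.~6.2]{K1}}]\label{lem:cylinder}
Let $P=M\cup_{\partial X}X$, mapped to $X$ by $f\cup\mathrm{id}$. Then $(X,P)$ has the structure of a (normal, Poincar\'e) pair of dimension $d+1$, such that $\alpha_P$ induces $\alpha_M$ on $M$ and $-\alpha_X$ on $X$, and
\[
\sigma'(X,P)=\sigma(f,b).
\]
\end{lem}

\begin{proof}
Let $i_M$ and $i_X$ be the two maps into $S[P]=S[M]\cup_{S[\partial X]}S$. Put $T=S[M]$, and map $S[P]$ to $T$ by $\mathrm{id}\cup f^!$. The fiber of this map is $S/S[\partial X]\simeq\Sigma^d\DD$, included by $i_Mf^!-i_X$. We obtain an equivalence $\rho_T\colon\Sigma^{d+1}\DD\to T/S[P]$ with boundary
\[
\alpha_P=(i_Mf^!-i_X)\alpha_X.
\]
This class induces $\alpha_M$ and $-\alpha_X$. So it makes $P$ a Poincar\'e space, being a union of two Poincar\'e pairs along their boundary \cite[\S2]{W2}. Let $\rho$ be the image of $\rho_T$ in $S/S[P]$. Then $T$ is the initial stable model for $(X,P)$, and $\bar T=K_f$.

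The structure map $S[P]\to RT$ is $\tau_M\cup R(f^!)\tau_X$. It sends $\alpha_P$ to the image of $\psi_f$. By the definition of $\psi_T$, it also sends $\alpha_P$ to the image of $\psi_T$. Since $D_2K_f\to RT$ is split injective, $\psi_T=\psi_f$.
\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:D}

We work over $Y$, with $\pi=\pi_1(Y)$. If $(W,P)$ exists, then $\sigma'(Y,P)=\sigma'(W,P)=0$ by Lemma \ref{lem:invariance}.

Conversely, assume that $\sigma'(Y,P)=0$. By (A3), the complex $(CK,\mu\psi_{T_0})$ has a $k$-connective quadratic Poincar\'e null-cobordism. Let $N$ be any such null-cobordism, and let $\nu$ be the given null homotopy of the image of $\mu\psi_{T_0}$ in $\Qd(N)$. Since $n\ge 4$, we have
\begin{equation}\label{eq:range}
k\ge 2\qquad\text{and}\qquad k+1\le 2k\le n\le 2k+1\le 3k-1.
\end{equation}

\medskip
\noindent{\it Step one: a stable model.}
By duality, the fiber of $CK\to N$ is equivalent to $N^{n-1-*}$. As in the proof of Lemma \ref{lem:cells}(iii), $N$ is equivalent to a finite free complex in degrees $\ge k$. So the fiber is equivalent to a finite free complex $L$ in degrees $\le n-1-k\le k$. By Lemma \ref{lem:cells}(ii), the map $L\to CK$ is induced by a map $\cL\to K$ with $\dim\cL\le k$. Set
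\[
F=K/\cL,\qquad T=T_0\cup_KF.
\]
Then $CF\simeq N$ under $CK$, so $F$ is $k$-connective. Moreover $T$ is a stable model with $\bar T=F$. The cofiber of
\[
\rho_T\colon\Sigma^n\DD=T_0/S[P]\to T/S[P]
\]
is $\Sigma\cL$, which has dimension $\le k+1$. In particular, $\dim T/S[P]\le n$.

\medskip
\noindent{\it Step two: lifting the normal invariant.}
The map $\psi_T\colon S^{n-1}\to\ell(D_2F)$ is the image of $\psi_{T_0}$, and $\nu$ is a null homotopy of $\mu\psi_T$. By Lemma \ref{lem:cells}(i) and \eqref{eq:range}, the map $\mu\colon\ell(D_2F)\to\Qd(N)$ is $n$-connected. Hence $\nu$ lifts to a null homotopy $\tilde\nu$ of $\psi_T$. Concatenating $\omega_T$ with $\tilde\nu$ gives a null homotopy of the image of $\alpha_P$ in $\ell(RT)$. This is a map
\[
z\colon\Sigma^n\DD\to RT/S[P].
\]
It lifts $\rho_T$, because $\tilde\nu$ lies in the fiber of $p$.

By construction, $\mu\delta z$ is the symmetric structure on the union
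\begin{equation}\label{eq:union}
(CT;CP,0)=(CT_0;CP,CK)\cup(N;CK,0),
\end{equation}
in which $N$ carries the symmetrization of $\nu$. By Lemma \ref{lem:poincare} and (A2), this union is Poincar\'e.

\medskip
\noindent{\it Step three: a section.}
Consider the commutative square
\[
\begin{CD}
\Sigma^n\DD @>z>> RT/S[P]\\
@V\rho_TVV @VVpV\\
T/S[P] @= T/S[P].
\end{CD}
\]
The right map is $2k$-connected, and the cofiber of the left map has dimension $\le k+1\le 2k$. So the square has a diagonal filler. Pulling it back along $T\to T/S[P]$, we obtain a section $\tau\colon T\to RT$ of $p$ under $S[P]$ such that $\tau\rho_T=z$.

\medskip
\noindent{\it Step four: destabilization.}
Since $\dim T/S[P]\le n\le 3k-1$, Theorem \ref{thm:destab} applies to $\tau$. It gives a homotopy finite space $W$, a $k$-connected map $W\to Y$ under $P$, and an equivalence $S[W]\simeq T$. Let
\[
\rho_W\colon S^n\to W^\xi/P^\xi
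\]
correspond to $\rho_T$. It maps to $\rho$, its boundary is $\alpha_P$, and
\begin{equation}\label{eq:z}
\tau_W\rho_W=z.
\end{equation}
Since $k\ge 2$, the space $W$ is connected and $\pi_1(W)=\pi$. By \eqref{eq:symm}, the symmetric structure of the normal pair $(W,P)$ is $\mu\delta\tau_W\rho_W=\mu\delta z$. So
\[
\cap[W]\colon C^{n-*}(\tilde W)\to C_*(\tilde W,\tilde P)
\]
is the duality map of \eqref{eq:union}, which is an equivalence. Therefore $(W,P)$ is a Poincar\'e pair. The fiber of $CW\to CY$ is $CF\simeq N$. \qed

\section{Proof of Theorems \ref{A}, \ref{B}, \ref{C} and Addendum \ref{E}}\label{sec:ABC}

\begin{proof}[Proof of Theorem \ref{B}]
By (A3), the given element of $L_d(\pi,w)$ is represented by a $\lfloor d/2\rfloor$-connective quadratic Poincar\'e complex $(N,\nu)$. Regard $(X,\partial X)$ as a (normal, Poincar\'e) pair of dimension $n=d\ge 4$, with normal invariant $\alpha_X$. Then $T_0=S$ and $K=0$, so $(N,\nu)$ is a null-cobordism of $CK$.

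Apply the construction of \S\ref{sec:D}, and write $M$ for $W$. We obtain a $\lfloor d/2\rfloor$-connected normal map $f\colon M\to X$ which is the identity on the boundary, with $S[M]\simeq S\vee F$ and $CF\simeq N$. The inclusion $S\to S\vee F$ is a map of stable models, so it is $f^!$.

Since $K=0$, the null homotopy $\tilde\nu$ is an element of $\pi_d\ell(D_2F)$, and $\omega_T$ represents $R(f^!)\tau_X\alpha_X$. Thus \eqref{eq:z} reads
\[
\tau_M\alpha_M=R(f^!)\tau_X\alpha_X+\tilde\nu .
\]
Comparison with \eqref{eq:kernel} gives $\psi_f=\tilde\nu$. Hence the quadratic kernel of $f$ is $(N,\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For $d\le 2$, see Proposition \ref{prop:low} below. Let $d\ge 3$, and suppose that $\sigma'(P,\alpha)=0$. Choose a finite skeleton $Y$ of $X$, of dimension at least two, through which $P\to X$ factors and to which $\alpha$ lifts. Then $\pi_1(Y)=\pi$, and $(Y,P)$ is a (normal, Poincar\'e) pair of dimension $d+1\ge 4$ whose obstruction vanishes. Theorem \ref{D} provides a null-bordism of $(P,\alpha)$. So $\sigma'$ is injective.

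Now let $d\ge 4$, and let $Y$ be a finite $2$-skeleton of $X$. Give $(Y,\emptyset)$ the zero normal invariant in dimension $d$. Its obstruction vanishes, by Lemma \ref{lem:invariance} applied to $\emptyset\to Y$. By Theorem \ref{D}, there is a connected Poincar\'e space $Q$ of dimension $d$ over $(X,\xi)$ with $\pi_1(Q)=\pi$. By Theorem \ref{B}, any $x\in L_d(\pi,w)$ is the obstruction of a normal map $M\to Q$. By Lemma \ref{lem:cylinder}, the pair $(Q,M\amalg Q)$ defines an element of $\cF_d(X,\xi)$ which $\sigma'$ sends to $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $P=M\cup_{\partial X}X$. By Lemma \ref{lem:cylinder}, the pair $(X,P)$ defines an element of $\cF_d(X,\xi)$ whose image under $\sigma'$ is $\sigma(f,b)=0$. By Theorem \ref{C}, this element is zero. So there is a Poincar\'e pair $(W,P)$ over $(X,\xi)$ whose normal invariant has boundary $\alpha_P$.

Write $P=M\cup(\partial X\times I)\cup X$, and extend the evident function $P\to I$ over $W$. Together with $W\to X$, this gives a map $W\to X\times I$ which is $f$ on one end and the identity on the rest of the boundary. It has degree one because $f$ does, and it pulls $\xi$ back to the Spivak fibration of $W$. It is therefore a normal cobordism rel boundary from $(f,b)$ to a normal map whose underlying map is the identity of $X$.
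\end{proof}

\begin{proof}[Proof of Addendum \ref{E}]
Use finitely generated projective modules in \S\ref{sub:alg}; the facts (A1)--(A3) are unchanged. Allow a cell structure to have infinitely many cells in a bounded range of dimensions. Replace the finite spectra over $Y$ by those which have such a structure and whose chain complex is finitely dominated.

By the Eilenberg swindle, a projective complex in degrees $[a,b]$, with $a<b$, is equivalent to a free complex in the same degrees. So the proof of Lemma \ref{lem:cells} applies, with the same dimension bounds. If $Y$ is finitely dominated, then $S$ is a retract of an object with finitely many cells. Thus $\DD$ exists and $C\DD\simeq(CY)^{-*}$. Lemma \ref{lem:cells}(ii) then gives $\dim\DD\le 0$.

The space $W$ of Theorem \ref{thm:destab} may now have infinitely many cells. However, its fundamental group is finitely presented and its chain complex $CT$ is finitely dominated. So $W$ is finitely dominated, by Wall's theorem \cite{W1}. Lastly, the classification quoted in the proof of Proposition \ref{prop:low} holds for finitely dominated Poincar\'e spaces. The rest of the argument is unchanged.
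\end{proof}

\section{Low dimensions}\label{sec:low}

This is the only section in which manifolds are used.

\begin{prop}\label{prop:low}
For connected $X$ we have $\cF_0(X,\xi)=\cF_1(X,\xi)=0$ and $\cF_2(X,\xi)\cong\Z_2$. The homomorphism $\sigma'$ is injective on these groups.
\end{prop}

\begin{proof}
Let $X'=X\times_{BG}BO$. The fiber $G/O$ of $X'\to X$ is simply connected, and $\pi_2(G/O)=\Z_2$. By the Hurewicz theorem and the Thom isomorphism, the group
\[
A_d=\pi_{d+1}(X^\xi/(X')^\xi)
\]
is zero for $d\le 1$, and is $\Z_2$ for $d=2$.

Let $(P,\alpha)$ represent an element of $\cF_d(X,\xi)$, with $d\le 2$. Every Poincar\'e space of dimension $\le 2$ is homotopy equivalent to a closed smooth manifold (\cite[\S4]{W2}, \cite{EM}, \cite{EL}), so we may take $P$ to be one. By the uniqueness of Spivak normal structures \cite[I.4.19]{B}, the stable normal bundle of $P$ is equivalent to $\xi$ by an equivalence carrying the collapse map to $\alpha_P$. This lifts $P\to X$ to $X'$. Let $\beta\in A_d$ be the image of $\alpha$.

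If $\beta=0$, then $\alpha$ lifts to $\pi_{d+1}((X')^\xi/P^\xi)$. Over $X'$ the fibration $\xi$ is a vector bundle, so transversality gives a smooth null-bordism of $(P,\alpha)$. This proves that $\cF_0=\cF_1=0$. Since $\beta$ is additive for disjoint unions, it also shows that the sum of any two nonzero elements of $\cF_2$ is zero. So $\cF_2$ has order at most two.

Finally, consider the normal map $S^1\times S^1\to S^2$ of Arf invariant one, placed over a point of $X$. By Lemma \ref{lem:cylinder}, it gives an element of $\cF_2(X,\xi)$ whose obstruction is the image of the generator of $L_2(\Z)$. This image is nonzero, because it is detected by the Arf invariant after base change along the augmentation $\Lambda\to\Z_2$.
\end{proof}

Let $\TT^d$ denote the $d$-torus. The group $L_d(\Z[\Z^d])$ contains $L_0(\Z)=\Z$ as a summand \cite{Sh}. So Proposition \ref{prop:low} and Lemma \ref{lem:cylinder} show that Theorem \ref{B}, and the surjectivity in Theorem \ref{C}, fail for $\TT^d$ when $d\le 2$. In the remaining dimension we have the following.

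\begin{prop}\label{prop:three}
If the conclusion of Theorem \ref{B} holds for $X=\TT^3$, then some finitely dominated aspherical Poincar\'e space of dimension three is not homotopy equivalent to a closed manifold.
\end{prop}

\begin{proof}
Rationally, the symmetric and quadratic $L$-groups agree and do not depend on the decoration. For an oriented, finitely dominated Poincar\'e space $M$ of dimension three with a map to $\TT^3$, set
\[
i(M)=\operatorname{sign}(M)-\deg(M)\operatorname{sign}(\TT^3)\in L_3(\Z[\Z^3])\otimes\mathbb Q,
\]
where $\operatorname{sign}$ is the symmetric signature. This is a Poincar\'e bordism invariant, so it is additive for disjoint unions and connected sums. It vanishes for manifolds, because $\Omega_3^{SO}(\TT^3)\cong\Z$ is generated by the identity map. For a normal map $M\to\TT^3$ it is the rational surgery obstruction \cite{R2}. By hypothesis, then, $i(M)\ne0$ for some $M$.

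By theorems of Turaev \cite{T} and Crisp \cite{Cr}, each component of $M$ is a connected sum of Poincar\'e spaces, each of which is aspherical or has virtually free fundamental group. The quotient of a finitely generated virtually free group by the subgroup generated by its torsion elements is a free group $\Phi$. So for a summand of the second kind, the map to $\TT^3$ factors through the graph $B\Phi$. Its degree is zero. Its rational symmetric signature is zero as well, because $L_3(\Z[\Phi])$ is a sum of copies of $L_3(\Z)=0$ and $L_2(\Z)=\Z_2$ \cite{Ca}. Hence $i$ is nonzero on some aspherical summand, and that summand is not homotopy equivalent to a closed manifold.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~T. Ahearn and N.~J. Kuhn, {\it Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. {\bf 2} (2002), 591--647.

\bibitem{B} W. Browder, {\it Surgery on simply-connected manifolds}, Springer, 1972.

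\bibitem{Nine} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle, {\it Hermitian K-theory for stable $\infty$-categories I: Foundations}, Selecta Math. {\bf 29} (2023).

\bibitem{Ca} S.~E. Cappell, {\it Mayer--Vietoris sequences in hermitian K-theory}, Algebraic K-theory III, Lecture Notes in Math. 343, Springer, 1973, 478--512.

\bibitem{CS} S.~E. Cappell and J.~L. Shaneson, {\it On four dimensional surgery and applications}, Comment. Math. Helv. {\bf 46} (1971), 500--528.

\bibitem{CR} M. Crabb and A. Ranicki, {\it The geometric Hopf invariant and surgery theory}, Springer, 2017.

\bibitem{Cr} J. Crisp, {\it The decomposition of 3-dimensional Poincar\'e complexes}, Comment. Math. Helv. {\bf 75} (2000), 232--246.

\bibitem{EL} B. Eckmann and P. Linnell, {\it Poincar\'e duality groups of dimension two, II}, Comment. Math. Helv. {\bf 58} (1983), 111--114.

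\bibitem{EM} B. Eckmann and H. M\"uller, {\it Poincar\'e duality groups of dimension two}, Comment. Math. Helv. {\bf 55} (1980), 510--520.

\bibitem{G} T.~G. Goodwillie, {\it Calculus III: Taylor series}, Geom. Topol. {\bf 7} (2003), 645--711.

\bibitem{HM} I. Hambleton and R.~J. Milgram, {\it Poincar\'e transversality for double covers}, Canad. J. Math. {\bf 30} (1978), 1319--1330.

\bibitem{HV} J.-C. Hausmann and P. Vogel, {\it Geometry on Poincar\'e spaces}, Math. Notes 41, Princeton Univ. Press, 1993.

\bibitem{Hi} J.~A. Hillman, {\it $PD_3$-complexes bound}, arXiv:2109.09947.

\bibitem{Ho} J.~P.~E. Hodgson, {\it Surgery on Poincar\'e complexes}, Trans. Amer. Math. Soc. {\bf 285} (1984), 685--701.

\bibitem{J} L. Jones, {\it Patch spaces: a geometric representation for Poincar\'e spaces}, Ann. of Math. {\bf 97} (1973), 306--343.

\bibitem{KT} R.~C. Kirby and L.~R. Taylor, {\it A survey of 4-manifolds through the eyes of surgery}, arXiv:math/9803101.

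\bibitem{K3} J.~R. Klein, {\it Poincar\'e duality embeddings and fiberwise homotopy theory}, Topology {\bf 38} (1999), 597--620.

\bibitem{K4} J.~R. Klein, {\it Moduli of suspension spectra}, Trans. Amer. Math. Soc. {\bf 357} (2005), 489--507; arXiv:math/0210258.

\bibitem{K1} J.~R. Klein, {\it On Poincar\'e surgery}, arXiv:2503.20052.

\bibitem{K2} J.~R. Klein, {\it Non-simply connected Poincar\'e surgery}, arXiv:2610.21100.

\bibitem{KMM} P. K\"uhl, T. Macko and A. Mole, {\it The total surgery obstruction revisited}, M\"unster J. Math. {\bf 6} (2013), 181--269.

\bibitem{Le} N. Levitt, {\it Poincar\'e duality cobordism}, Ann. of Math. {\bf 96} (1972), 211--244.

\bibitem{Lu} J. Lurie, {\it Higher algebra}, 2017.

\bibitem{NS} T. Nikolaus and P. Scholze, {\it On topological cyclic homology}, Acta Math. {\bf 221} (2018), 203--409.

\bibitem{Q} F. Quinn, {\it Surgery on Poincar\'e and normal spaces}, Bull. Amer. Math. Soc. {\bf 78} (1972), 262--267.

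\bibitem{R1} A. Ranicki, {\it The algebraic theory of surgery I. Foundations}, Proc. London Math. Soc. {\bf 40} (1980), 87--192.

\bibitem{R2} A. Ranicki, {\it The algebraic theory of surgery II. Applications to topology}, Proc. London Math. Soc. {\bf 40} (1980), 193--283.

\bibitem{R4} A. Ranicki, {\it Algebraic $L$-theory and topological manifolds}, Cambridge Tracts in Math. 102, Cambridge Univ. Press, 1992.

\bibitem{R5} A. Ranicki, {\it Algebraic Poincar\'e cobordism}, arXiv:math/0008228.

\bibitem{Sh} J.~L. Shaneson, {\it Wall's surgery obstruction groups for $G\times\Z$}, Ann. of Math. {\bf 90} (1969), 296--334.

\bibitem{T} V.~G. Turaev, {\it Three-dimensional Poincar\'e complexes: homotopy classification and splitting}, Math. USSR-Sb. {\bf 67} (1990), 261--282.

\bibitem{W1} C.~T.~C. Wall, {\it Finiteness conditions for CW complexes II}, Proc. Roy. Soc. Ser. A {\bf 295} (1966), 129--139.

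\bibitem{W2} C.~T.~C. Wall, {\it Poincar\'e complexes I}, Ann. of Math. {\bf 86} (1967), 213--245.

\bibitem{We} M. Weiss, {\it Surgery and the generalized Kervaire invariant I, II}, Proc. London Math. Soc. {\bf 51} (1985), 146--192, 193--230.

\bibitem{WW} M. Weiss and B. Williams, {\it Automorphisms of manifolds and algebraic K-theory: Part III}, Mem. Amer. Math. Soc. {\bf 231} (2014); arXiv:1308.4047.

\end{thebibliography}
\end{document}
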